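\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}\newcommand{\cS}{\mathcal S}\newcommand{\cF}{\mathcal F}
\newcommand{\sD}{\mathscr D}\newcommand{\sE}{\mathscr E}\newcommand{\sR}{\mathscr R}\newcommand{\sX}{\mathscr X}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\GG}{\mathbb G}\newcommand{\NN}{\mathbb N}
\newcommand{\rH}{\mathrm H}\newcommand{\rI}{\mathrm I}\newcommand{\rJ}{\mathrm J}\newcommand{\rM}{\mathrm M}
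\newcommand{\bV}{\mathbf V}\newcommand{\bA}{\mathbf A}\newcommand{\bR}{\mathbf R}\newcommand{\bM}{\mathbf M}
\newcommand{\sfG}{\mathsf G}\newcommand{\sfH}{\mathsf H}
\newcommand{\fa}{\mathfrak a}\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fP}{\mathfrak P}\newcommand{\fg}{\mathfrak g}
\newcommand{\PP}{\lozenge}\newcommand{\BK}{\mathrm{BK}}\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Char}{char}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\pfv}{pf}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\length}{length}\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Tame deformations of Bessel periods]{Tame deformations of Bessel periods and Selmer groups over the ordinary Rankin--Selberg eigenvariety}
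\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Y.~Liu conjectured that, on the normal locus of the ordinary eigenvariety of $\mathrm U(n)\times\mathrm U(n+1)$, twice the divisor of the Bessel period is the characteristic divisor of the Rankin--Selberg Selmer group. He proved one inequality on the tempered locus, under Fontaine--Laffaille, minimality and distinguishedness hypotheses. We prove this inequality on the whole normal locus without those hypotheses, and we prove an integral version. In the definite case the inequality is strict along every divisor outside the tempered locus. Such divisors occur, so the conjecture is false as stated.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to Beilinson, Bloch and Kato, the Selmer group of a self-dual motive should be governed by its $L$-function at the center. For Rankin--Selberg products on $\GL_n\times\GL_{n+1}$ over a CM field, Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} bounded the rank of this group by means of Gan--Gross--Prasad periods and cycles, extending the method of Bertolini and Darmon \cite{BD05}. Liu, Tian and Xiao \cite{LTX} then proved one divisibility in the anticyclotomic main conjecture. For root number $-1$, Lai and Skinner \cite{LS} gave a second approach. It allows general weights, but concerns the twists of one representation and requires special elements in its image. Liu \cite{Liu} formulated a main conjecture over the whole ordinary eigenvariety, and proved half of it on an open subset under a long list of hypotheses.

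In this article we remove the restriction to that subset and most of the hypotheses, and we show that the conjectured equality fails outside the subset.

We keep the notation of \cite{Liu}. Fix a CM extension $F/F^+$ and a finite set $\spadesuit^+$ of primes of $F^+$ containing those above the rational primes ramified in $F$. Fix an \emph{odd} prime $p$ not below $\spadesuit^+$, a set $\PP^+$ of $p$-adic places of $F^+$, and a coefficient ring $\Z_q$. Let $\spadesuit$, $\PP$ and $\Sigma_p$ be the sets of places of $F$ above $\spadesuit^+$, $\PP^+$ and $p$. For $n\geq1$ write $\{n,n+1\}=\{n_0,n_1\}$ with $n_\alpha=2r_\alpha+\alpha$. We also fix:
\begin{itemize}
\item an interlacing pair $\xi$ of dominant weights, trivial at $\PP^+$;
\item a definite or indefinite datum $\bV$ as in \cite[Definition 4.2]{Liu}, with $\mathfrak m=\emptyset$. It gives the group $\sfG=\mathrm U(\mathrm V_n)\times\mathrm U(\mathrm V_{n+1})$, its diagonal subgroup $\sfH$, a level $\mathrm K$ away from $\PP^+$, and a Borel subgroup at $\PP^+$ with Levi quotient $\mathsf T$;
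\item a pair $\gamma=(\gamma_n,\gamma_{n+1})$ of hermitian residual representations, unramified outside $\spadesuit\cup\Sigma_p$;
\item a subgroup $\rJ$ of the maximal compact subgroup $\rI^0$ of $\mathsf T(F^+_{\PP^+})$. Put $\Lambda_\rJ=\Z_q[[\rI^0/\rJ]]$.
\end{itemize}

Let $\cD_\rJ$ be the module of $\rJ$-invariant ordinary distributions localized at $\gamma$. It is dual to ordinary automorphic forms if $\bV$ is definite, and to ordinary middle cohomology otherwise. Its Hecke algebra $\cE_\rJ$ carries the Rankin--Selberg representation $\cR_\rJ$ of $\Gamma_F=\Gal(\overline F/F)$, of rank $n(n+1)$. The Bloch--Kato conditions at finite level define, in the limit, the Selmer group $\rH^1_f(F,\cR_\rJ)$ and the module $\cX_\rJ=\rH^1_f(F,\cR_\rJ^*(1))^*$. Script letters denote the same objects with $p$ inverted.

The \emph{Bessel period} is an element $\lambda_\rJ\in\cD_\rJ^\sfH$ in the definite case, and a class $\kappa_\rJ\in\rH^1_f(F,\cD_\rJ)^\sfH$ in the indefinite case. On a normal integral open subscheme $\sE'$ of $\Spec\sE_\rJ$, a torsion module $M$ has the divisor $\Char_{\sE'}M=\sum_z\length(M_z)\,z$, summed over points of codimension one. We write $\per_{\sE'}$ for the divisor of $\sD_\rJ^\sfH/\lambda_\rJ$, respectively of $\rH^1_f(F,\sD_\rJ)^\sfH/\kappa_\rJ$.

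Put $\overline\rho_\alpha=\gamma^\natural_{n_\alpha}(r_\alpha)$, and consider the following conditions.
\begin{itemize}
\item[(G1)] The representation $\overline\rho_0\otimes\overline\rho_1$ of $\Gamma_F$ is absolutely irreducible.
\item[(G2)] Both $\gamma_n$ and $\gamma_{n+1}$ are cohomologically generic \cite[Definition D.1.1]{LTXZZ}: they occur only in the middle degree in the mod $p$ cohomology of standard indefinite unitary Shimura varieties.
\item[(LR)] There is a \emph{level-raising prime} \cite[Definition 8.1]{Liu}. This is a prime $\fl$ of $F^+$, inert in $F$ and of degree one over an odd prime $\ell\neq p$ not below $\spadesuit^+$, such that:
\begin{itemize}
\item $p\nmid\prod_{i=1}^{n_0}(1-(-\ell)^i)$, and some CM type of $F$ is defined over $\Q_{\ell^2}$;
\item the Frobenius of $F_\fl$ has $1$ as a simple eigenvalue on $\overline\rho_0$, on $\overline\rho_1$ and on $\overline\rho_0\otimes\overline\rho_1$;
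\item it has neither the eigenvalue $-\ell$ on $\overline\rho_0$ nor the eigenvalue $-\ell^{-1}$ on $\overline\rho_1$.
\end{itemize}
\end{itemize}

\begin{conjecture}[{\cite[Conjectures 1.1 and 11.2]{Liu}}]\label{conj}
Assume {\rm(G1)}, and also {\rm(G2)} if $\bV$ is indefinite. Suppose that the Bessel period is nonzero on an irreducible component $\sE'$ of the normal locus of $\Spec\sE_\rJ$.
\begin{enumerate}
\item If $\bV$ is definite, then over $\sE'$ the module $\rH^1_f(F,\sR_\rJ)$ is zero and $\sX_\rJ$ is torsion. If $\bV$ is indefinite, these two modules and $\rH^1_f(F,\sD_\rJ)^\sfH$ have generic rank one.
\item We have $2\per_{\sE'}=\Char_{\sE'}(\sX_\rJ^\tor)$.
\end{enumerate}
\end{conjecture}

For $w\in\PP$ let $\sR^+_w\subseteq\sR_\rJ$ be the ordinary submodule $\mathrm{Fil}^{-1}_w$, of half the rank. The \emph{tempered locus} is obtained from the normal locus by removing the prime divisors along which, for some $w\in\PP$, the next graded piece $\mathrm{Gr}^0_w$ has nonzero $\Gamma_{F_w}$-coinvariants.

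\begin{theorem}\label{main}
Assume {\rm(G1)} and {\rm(G2)}, and also {\rm(LR)} if $\bV$ is definite. Let $\sE'$ be as in Conjecture \ref{conj}. Then part {\rm(1)} of the conjecture holds, and
\[
2\per_{\sE'}\geq\Char_{\sE'}(\sX_\rJ^\tor).
\]
If $\bV$ is definite, we have more precisely
\begin{equation}\label{eq:main}
2\per_{\sE'}\geq\Char_{\sE'}(\sX_\rJ)+\sum_{w\in\PP}\Char_{\sE'}\rH^2(F_w,\sR_w^+),
\end{equation}
and the last sum contains every prime divisor of $\sE'$ outside the tempered locus.
\end{theorem}

\begin{theorem}\label{counter}
There is a definite example, with $n=1$, $F^+=\Q(\sqrt2)$ and $p=23$, in which Theorem \ref{main} applies and $\sE'$ has a prime divisor outside the tempered locus. Hence Conjecture \ref{conj}{\rm(2)} is false.
\end{theorem}

We deduce Theorem \ref{main} from an integral statement, which includes the divisors above $p$. Call \emph{branch} the normalization $A$ of an irreducible component of $\Spec\cE_\rJ$ in a finite extension of its function field. Let $\cS_A$ and $\cX_A$ be the Selmer group and the dual Selmer module of $\cR_A=\cR_\rJ\otimes A$, for the saturated Bloch--Kato conditions of \S\ref{s:selmer}.

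\begin{theorem}\label{integral}
Assume {\rm(G1)} and {\rm(G2)}, and also {\rm(LR)} if $\bV$ is definite. Let $A$ be a branch.
\begin{enumerate}
\item Let $\bV$ be definite, and let $\varphi\colon\cD_\rJ\to A$ be $\cE_\rJ$-linear with $\zeta=\varphi(\lambda_\rJ)\neq0$. Then $\cS_A=0$, the module $\cX_A$ is torsion, and $\Char\cX_A\leq2\operatorname{div}\zeta$ on $\Spec A$.
\item Let $\bV$ be indefinite, and let $\varphi\colon\cD_\rJ\to\cR_A$ be $\cE_\rJ[\Gamma_F]$-linear with $\zeta=\varphi(\kappa_\rJ)\neq0$. Then $\cS_A$ and $\cX_A$ have rank one, and $\Char\cX_A^\tor\leq2\Char(\cS_A/\zeta)$ on $\Spec A$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Liu's result \cite[Theorems 1.2 and 11.5]{Liu} concerns the tempered locus. It assumes conditions (G1)--(G8), the bound $p>2(n_0+1)$, and two Fontaine--Laffaille conditions on $\xi$. His (G4) implies (LR). We drop everything else except (G1) and (G2). In the indefinite case, for odd $p$, our hypotheses are those of the conjecture.
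\item For $\PP^+=\emptyset$, Theorem \ref{integral}(1) bounds the length of the Bloch--Kato Selmer group by twice the valuation of the period of any integral eigenform. There is no error term, and the weight is any interlacing weight.
\item We do not prove any reverse inequality. The excess in \eqref{eq:main} comes from trivial zeros, as in \cite{BD96}. Our proof bounds Nekov\'a\v r's Selmer complex, which accounts for them, and Theorem \ref{counter} does not contradict a main conjecture for that complex.
\end{enumerate}
\end{remark}

\begin{remark}
We inherit from \cite[Remark 1.4]{Liu} the standard description of the Galois action on the cohomology of unitary Shimura varieties. As there, it is a hypothesis only when $F^+=\Q$ and $n>2$.
\end{remark}

The proof uses no bipartite Euler system. Thorne's vanishing theorem for adjoint Selmer groups \cite{Tho} replaces the $R=\mathbb T$ theorem in the first reciprocity law, at the price of a factor $\eta\neq0$. Thus $\eta$ times the period essentially annihilates Selmer groups. We then twist by characters ramified at auxiliary primes until the Selmer complex is given by a generic alternating matrix. Its Pfaffian is prime and does not divide $\eta$, so annihilation becomes the sharp divisibility.

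Ultraproducts of auxiliary primes were used for Euler systems by Sweeting \cite{Swe}. Making Bockstein maps generic by commutators is a technique that Xu \cite{Xu} develops in the cyclotomic setting, and that he attributes to an OpenAI manuscript and to Fan and Wan. Lemma \ref{generic} is a self-dual version of it. The tame norm relation is due to Lai and Skinner \cite{LS}.

\section{Some preliminaries}\label{s:prelim}

In this section we list the facts taken from \cite{Liu} and prove two lemmas on Galois representations. We omit $\rJ$ when it is trivial. For $N\in\{n,n+1\}$, a superscript $N$ denotes the objects attached to $\mathrm U(\mathrm V_N)$ alone. Let $\epsilon$ be the cyclotomic character, and let a bar on a Galois element or a place denote complex conjugation.

Fix a set $S\supseteq\spadesuit\cup\Sigma_p$, consisting of all primes of $F$ above finitely many rational primes, such that $O_{F,S}$ is principal. For $S'\supseteq S$ let $G_{S'}$ be the Galois group of the maximal extension of $F$ unramified outside $S'$, and put
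\[
K_m(S')=F\big(\mu_{p^m},(O_{F,S'}^\times)^{1/p^m}\big).
\]
A closed point $y$ of the generic fiber of an eigenvariety or of a branch is \emph{arithmetic} if $\rI^0$ acts at $y$ through a finite quotient. Write $V_y$ for the fiber of $\cR$. We use the following facts \cite[Propositions 3.8 and 4.10, Remarks 4.12 and 4.13, Lemmas 4.14 and 4.15]{Liu}.
\begin{itemize}
\item[(E1)] The module $\cD_\rJ=\cD\otimes_\Lambda\Lambda_\rJ$ is finite projective over $\Lambda_\rJ$, and $\cE_\rJ$ is reduced. In particular arithmetic points are dense in every branch. In the indefinite case $\cD_\rJ=\cD^\flat_\rJ\otimes_{\cE_\rJ}\cR_\rJ$. In the definite case put $\cD^\flat_\rJ=\cD_\rJ$. The same statements hold for each factor. On the normal locus, $(\sD_\rJ^\flat)^\sfH$ is a saturated submodule of rank at most one.
\item[(E2)] At a classical point, $V_y$ and its two factors are pure at every finite place, and $V_y$ has weight $-1$. At $w\in\Sigma_p\setminus\PP$ the factors are crystalline, with weights determined by $\xi$. At $w\in\PP$ the factor of rank $N$ is upper triangular, and its diagonal characters $\psi^N_{w,0},\dots,\psi^N_{w,N-1}$ are given by the action of $\mathsf T$ through class field theory. At an arithmetic point $\psi^N_{w,i}$ equals $\epsilon^{-i}$ on an open subgroup of inertia.
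\end{itemize}
Since $\gamma$ is hermitian, there is a perfect symmetric pairing $\cR\times\cR\to\cE(1)$ with $\langle ga,\overline gb\rangle=g\langle a,b\rangle$.

Purity gives $\rH^0(F_w,V_y)=\rH^2(F_w,V_y)=0$ for all $w$, and $\rH^1(F_w,V_y)=0$ for $w\nmid p$. For $w\mid p$ it gives $\rH^1_e=\rH^1_f=\rH^1_g$. If $y$ is arithmetic and $w\in\PP$, this space is the image of $\rH^1(F_w,V_y^+)$, because that image lies between $\rH^1_e$ and $\rH^1_g$. Over a branch, $\cR_w^+$ denotes the saturated submodule that gives $V_y^+$ generically. It is a direct summand at arithmetic points, where the $\psi^N_{w,i}$ are distinct.

We use twice the following theorem of T.~Liu \cite{TL}. If each quotient $T/p^j$ of a Galois lattice $T$ over a $p$-adic field is a subquotient of a lattice in a semistable representation with weights in a fixed interval, then $T[1/p]$ is semistable.

Consider pairs consisting of a conjugate self-dual deformation $\rho$ of the reduction of $\cR^N$, unramified outside $S$, and a character of $\mathsf T^N(F^+_{\PP^+})$ lifting one of the residual characters of $\cE^N$. On finite quotients impose the following conditions.
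\begin{itemize}
\item[(i)] At $w\in\Sigma_p\setminus\PP$, the representation $\rho$ is a subquotient of a semistable lattice with weights in a fixed interval containing those given by $\xi$.
\item[(ii)] At $w\in\PP$, the characteristic polynomial of $\rho(g)$ is $\prod_i(X-\psi^N_{w,i}(g))$, and $\prod_{i=0}^{N-1}(\rho(g_i)-\psi^N_{w,i}(g_i))=0$, for all $g,g_i\in\Gamma_{F_w}$.
\end{itemize}
This problem is represented by a finite product $R^N$ of complete noetherian local rings, and $R^N$ surjects onto $\cE^N$.

\begin{lemma}\label{etale}
Let $y$ be an arithmetic point of $\cE^N$.
\begin{enumerate}
\item The fiber of $R^N$ over $\Lambda^N$ is reduced of dimension zero at $y$.
\item There is $\eta\in\cE^N$ with $\eta(y)\neq0$ and the following property. Let $W'\subseteq W$ be $R^N$-modules, let $W''$ be an $\cE^N$-module, and let $f\colon W'\to W''$ be $R^N$-linear. If $f$ extends $\Lambda^N$-linearly to $W$, then $\eta f$ extends $R^N$-linearly to $W$.
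\end{enumerate}
\end{lemma}

\begin{proof}
(1) The representation $\rho_y$ stays irreducible over $F(\mu_{p^\infty})$. Otherwise it would be isomorphic to its twist by a nontrivial finite order character of $\Gal(F(\mu_{p^\infty})/F)$. Such a character is ramified at every $w\mid p$, which contradicts (E2). Under this irreducibility condition, the main theorem of \cite{Tho} gives $\rH^1_f(F^+,\operatorname{ad}\rho_y)=0$.

Take a tangent vector to the fiber. The corresponding deformation is semistable at $\Sigma_p\setminus\PP$ by (i). At $w\in\PP$, condition (ii) makes it triangular, with diagonal characters that are unramified deformations of those at $y$. So it is potentially ordinary, hence de Rham. By purity, $\operatorname{ad}\rho_y$ has $\rH^1_g=\rH^1_f$ above $p$ and $\rH^1=\rH^1_f$ elsewhere. The deformation is therefore trivial, and so are the deformations of its diagonal characters.

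(2) The ring $R^N\otimes_{\Lambda^N}\cE^N$ is noetherian. Let $J$ be the kernel of its multiplication map to $\cE^N$. By (1) and Nakayama's lemma, $J$ vanishes at $(y,y)$. So some $\delta=\sum a_i\otimes b_i$ kills $J$ and is nonzero at $(y,y)$. Put $\eta=\sum a_ib_i$. If $\tilde f$ is a $\Lambda^N$-linear extension of $f$, then $v\mapsto\sum b_i\tilde f(a_iv)$ is $R^N$-linear and extends $\eta f$.
\end{proof}

\begin{lemma}\label{element}
For every branch $A$ there is $g\in\Gamma_F$, trivial on all the fields $K_m(S)$, with $\det(1-g\mid\cR_A)\neq0$.
\end{lemma}

\begin{proof}
Take an arithmetic point $y$. Let $\fg$ be the Lie algebra of the image of $\Gamma_F$ in $\GL(V_y)\times\Z_p^\times$, and put $\fg_1=\ker d\epsilon$. Let $\fg_2\subseteq\fg_1$ correspond to $\bigcup_mK_m(S)$. Kummer theory shows that $\fg_1/\fg_2$ is a sum of copies of $\Q_p(1)$, whereas $\fg_1\subseteq\operatorname{End}V_y$ has weight zero. Hence $\fg_1=\fg_2$, and it suffices to find an element of $\fg_1$ that is invertible on $V_y$.

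Suppose there is none. On a Cartan subalgebra of $\fg\otimes\mathbb C_p$, the product of the weights of $V_y$ then vanishes on the hyperplane $d\epsilon=0$. So some weight equals $a\,d\epsilon$ with $a\in\mathbb C_p$. Conjugates of a Cartan subalgebra are Zariski dense, so $a\,d\epsilon(X)$ is an eigenvalue of every $X\in\fg\otimes\mathbb C_p$. The Hodge--Tate operator lies in this algebra \cite{Sen}, whence $a\in\Z$. Taking for $X$ the logarithm of a power of Frobenius, we obtain a Frobenius eigenvalue of even weight. This contradicts (E2).
\end{proof}

\section{Selmer complexes over a branch}\label{s:selmer}

In this section we define the Selmer modules of Theorem \ref{integral} and express its conclusion through determinants. Let $A$ be a branch. For $w\in S$, let $L_w^\BK\subseteq\rH^1(F_w,\cR_A)$ consist of the classes that specialize into $\rH^1_f(F_w,V_y)$ at every arithmetic point $y$. Let $L_w$ be its saturation.

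\begin{lemma}\label{local}
\begin{enumerate}
\item If $w\nmid p$, then $L_w^\BK=L_w=\rH^1(F_w,\cR_A)$, a torsion module.
\item If $w\in\Sigma_p\setminus\PP$, then $L_w^\BK=L_w$. At each arithmetic point it is a direct summand with fiber $\rH^1_f(F_w,V_y)$.
\item If $w\in\PP$, then $L_w^\BK$ contains the image of $\rH^1(F_w,\cR_w^+)$, with torsion quotient.
\item The modules $L_w$ and $L_{\overline w}$ are exact annihilators under the $A$-valued Tate pairing.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from purity. For (2), choose cocycles $c_1,\dots,c_h$ generating $\rH^1(F_w,\cR_A)$. Over $A[X_1,\dots,X_h]/(X)^2$, form the extension of the trivial representation by $\cR$ with cocycle $\sum X_ic_i$. By \cite[Theorem 2.5.5]{Kis}, after inverting $p$ there is an ideal whose points in finite $\Q_p$-algebras are exactly those at which this extension is semistable with weights in a fixed large interval. This ideal lies in $(X)$, so it is generated by the rows of a matrix $\Psi$ over $A$.

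Testing on dual numbers shows that $\sum a_ic_{i,y}\in\rH^1_f(F_w,V_y)$ if and only if $\Psi(y)a=0$. Hence $\rH^1(F_w,\cR_A)/L_w^\BK$ is the image of $\Psi$, which is torsion free. The rank of $\Psi(y)$ is $\dim\rH^1/\rH^1_f$, which is independent of $y$. This proves (2).

The inclusion in (3) was noted in \S\ref{s:prelim}. By generic base change, the image of $\rH^1(F_w,\cR_w^+)$ spans $\rH^1_f(F_w,V_y)$ for general $y$, which gives (3). Finally, $L_w$ and $L_{\overline w}$ are orthogonal by density, have complementary ranks by (1)--(3), and are saturated.
\end{proof}

Let $\cS_A\subseteq\rH^1(G_S,\cR_A)$ be defined by the conditions $L_w$, and put
\[
\cX_A=\coker\Big(\bigoplus_{w\in S}L_w\to\rH^2_c(G_S,\cR_A)\Big).
\]
By Poitou--Tate duality, $\cX_A$ is the Pontryagin dual of the Selmer group of $\cR_A^*(1)$ for the dual conditions. These two modules are $\rH^1$ and $\rH^2$ of the Selmer complex
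\begin{equation}\label{eq:SC}
C=\operatorname{Cone}\Big(\mathrm R\Gamma(G_S,\cR_A)\oplus\bigoplus_{w\in S}L_w[-1]\to\bigoplus_{w\in S}\mathrm R\Gamma(F_w,\cR_A)\Big)[-1].
\end{equation}

\begin{definition}
Let $B$ be a noetherian local domain with $2\in B^\times$ and fraction field $K$. A perfect complex $D$ over $B$ is \emph{alternating} if it has amplitude $[1,2]$ and carries a perfect graded-antisymmetric pairing $D\otimes D\to B[-3]$.

Suppose only that $D$ is perfect and $D_K$ is alternating. Let $\Det D$ be its determinant, with terms of odd degree counted positively. We say that $\zeta\in K^\times$ \emph{bounds} $D$ if $D_K$ is acyclic and $\zeta^2\in\Det D\subseteq K$. We say that a nonzero $\zeta\in\rH^1(D_K)$ \emph{bounds} $D$ if it spans $\rH^1(D_K)$ and
\[
\zeta\otimes\langle\zeta,-\rangle\in\Det D\subseteq\rH^1(D_K)\otimes\rH^2(D_K)^\vee.
\]
\end{definition}

Choose a minimal model of an alternating complex and antisymmetrize the pairing on it. This presents the complex as $[B^s\xrightarrow{\Phi}B^s]$, where $\Phi$ is an alternating matrix with entries in the maximal ideal. Let $\Pf\Phi$ be its Pfaffian, which is zero for odd $s$. Let $\pfv\Phi\in\ker\Phi$ be the vector of its signed Pfaffians of size $s-1$, which is zero for even $s$.

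\begin{lemma}\label{bound}
\begin{enumerate}
\item Let $B$ be normal and $D$ alternating. Then $\zeta\neq0$ bounds $D$ if and only if $\zeta\in B\Pf\Phi$, respectively $\zeta\in B\pfv\Phi$. In that case, if $B$ is a discrete valuation ring, the length of $\rH^2(D)^\tor$ is at most twice that of $B/\zeta$, respectively of $\rH^1(D)/\zeta$.
\item Let $B$ be normal, $\fp$ a prime ideal, and $D$ perfect with $D_\fp$ alternating. Suppose that $\zeta$ bounds $D_\fq$ for every prime $\fq$ of height at most one. Then $\zeta$ is defined over $B_\fp$, and its reduction modulo $\fp$, if nonzero, bounds $D\otimes^{\mathrm L}B/\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the identities $\det\Phi=(\Pf\Phi)^2$ and, for odd $s$, $\operatorname{adj}\Phi=\pfv\Phi\cdot{}^t\!\pfv\Phi$. In (2), the element $\zeta$ bounds $D$ because $\Det D$ is invertible and $B$ is normal. Apply (1) over $B_\fp$. If $\zeta$ is nonzero modulo $\fp$, so is $\Pf\Phi$, respectively $\pfv\Phi$. Hence the minimal model of $D_\fp$ has $s=0$, respectively $s=1$. Its cohomology is then free, and the description of its determinant commutes with reduction.
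\end{proof}

The complex $C$ is alternating at every prime of height at most one. Indeed, by Shapiro's lemma it is a Selmer complex over $F^+$ for the induced representation, on which our symmetric pairing induces a symplectic form. Represent $L_w[-1]$ by the $0$-cochains together with the $1$-cocycles whose class lies in $L_w$. These subcomplexes are orthogonal. Over a discrete valuation ring they are orthogonal complements in the derived sense, since the $L_w$ are saturated. The duality and symmetry results of \cite[Chapter 6]{Nek} give the pairing. Over the residue field $\rH^0$ vanishes by (G1), and $\rH^3$ by duality, which gives the amplitude.

The same argument applies when $L_w[-1]$ is replaced by $\mathrm R\Gamma(F_w,\cR_w^+)$ for all $w\in\PP$. With this choice it also applies at every prime that specializes to an arithmetic point, where $\cR_w^+$ and the remaining $L_w$ are direct summands.

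\section{Tame twists of Bessel periods}\label{s:twist}

In this section we extend the Bessel period to ring class characters of tame conductor. Fix an isomorphism $\Z_p(1)\simeq\Z_p$, and let $t_w$ be the resulting tame character of inertia at $w\nmid p$.

Let $S'\supseteq S$ be finite and stable under conjugation. Let $w\notin S'$ be a prime of degree one that splits completely in $K_m(S')$. Since $O_{F,S'}$ is principal, class field theory gives a character $\Gamma_F\to\Z/p^m$ that is unramified outside $w$, equals $t_w$ on inertia at $w$, and vanishes on the decomposition groups at $S'$. Subtract its conjugate and call the result $\chi_w$. It satisfies $\chi_w(\overline g)=-\chi_w(g)$, and it equals $t_w$ and $t_{\overline w}$ on the two inertia groups.

A \emph{tame datum} $Q$ of exponent $m$ is a tuple $(\chi_{w_1},\dots,\chi_{w_r})$ of such characters, with the $w_i$ above distinct primes of $F^+$. We also write $Q$ for the set of all $w_i$ and $\overline w_i$. It defines a character $\chi\colon\Gamma_F\to\Delta=(\Z/p^m)^r$.

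At the place below $w_i$ we have $\sfG=\GL_n\times\GL_{n+1}$ over a local field with ring of integers $O$, whose residue field has order $\mathrm q\equiv1\bmod p^m$. Use the Satake isomorphism over $\Z/p^m$ with $\mathrm q^{1/2}=1$. Let $\mathtt P$ be the Hecke operator $\prod_{j,k}(1-x_jy_k)$, where $x_j$ and $y_k$ are the Satake variables of the two factors. The next lemma is the form of the norm relation of \cite{LS} that we need. We prove it by a fixed point argument in the style of \cite{TV}.

\begin{lemma}\label{tame}
The $\Z/p^m$-valued function $\mathtt P\mathbf 1_{\sfH\mathrm K}$ is supported on the double cosets $\sfH g\mathrm K$ for which $\det(\sfH\cap g\mathrm Kg^{-1})$ consists of principal units.
\end{lemma}

\begin{proof}
View $g\mathrm K$ as a pair of lattices. Suppose that it is fixed by some $h\in\sfH$ whose determinant is not a principal unit. Then $e=\lim_j(h-1)^{j!}$ is an idempotent of rank $a\geq1$ that preserves both lattices. Let $u\in\mu_{\mathrm q-1}(O)$ act through $1+(u-1)e\in\sfH$. This action is free on the pairs of lattices that are not stable under $e$.

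So, modulo $p^m$, the sum defining $(\mathtt P\mathbf 1_{\sfH\mathrm K})(g)$ can be computed on the Levi subgroup
\[
(\GL_a\times\GL_a)\times(\GL_{n-a}\times\GL_{n+1-a}).
\]
The same count shows that restriction of Hecke operators to this subgroup is the constant term map. Thus the restriction of $\mathtt P$ is divisible by $\prod_{j,k\leq a}(1-x_jy_k)$. On the characteristic function of the diagonal in $\GL_a\times\GL_a$, this factor acts through the substitution $y_k=x_k^{-1}$, hence by zero.
\end{proof}

Through $\det\colon\sfH\to\mathrm U(1)$, the character $\chi$ gives an automorphic character $\chi_\sfH$. We fix its sign so that it defines a section of $\Z_q[\Delta](\chi)$ on the Shimura variety of $\sfH$, for every indefinite datum.

Consider functions $f$ on $\sfG(F_Q^+)/\mathrm K_Q$, with values in $\Z_q[\Delta]$ and finite support modulo $\sfH$, such that $f(hg)=\chi_\sfH(h)f(g)$. To $f$ attach the sum, over double cosets $g$, of the translate by $g$ of the diagonal cycle of level $\sfH\cap g\mathrm Kg^{-1}$, weighted by $\chi_\sfH\cdot f(g)$. This construction is Hecke equivariant and commutes with change of coefficients; see \cite[\S2]{LS}.

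At each prime of $Q$, lift $\mathtt P\mathbf 1_{\sfH\mathrm K}$ to an $\sfH$-invariant integral function with the same support, and multiply it by $\chi_\sfH(g_n)$. By Lemma \ref{tame} the result is right $\mathrm K$-invariant. Let $f$ be the product of these functions. The compatibilities in \cite[\S\S6--7]{Liu} are local at $\PP^+$, where $\chi_\sfH$ is trivial. They therefore give
\[
\lambda_Q\in\cD_\rJ[\Delta],\qquad\text{respectively}\qquad\kappa_Q\in\rH^1(G_{S\cup Q},\cD_\rJ[\Delta](\chi)).
\]
At $w\in S$ the character $\chi$ is trivial, and $\kappa_Q$ comes from algebraic cycles. So its localization lies in $\rH^1_f(F_w,\cD_\rJ)[\Delta]$, as in \cite[Lemma 7.2]{Liu}. Hecke equivariance gives the following relation.
\begin{itemize}
\item[(N)] Modulo $p^m$, killing the $i$-th factor of $\Delta$ sends the period of $Q$ to the period of $Q\setminus\{w_i,\overline w_i\}$ multiplied by $\det(1-\chi(\phi_i)^{\pm1}\phi_i^{\pm1}\mid\cR_\rJ)$. Here $\phi_i$ is a Frobenius at $w_i$.
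\end{itemize}
The two signs depend on conventions and will play no role.

\section{First explicit reciprocity law without rigidity}

In this section $\bV$ is definite, and $A$ and $\varphi$ are as in Theorem \ref{integral}. Choose $\eta\in\cE^{n_0}$ by Lemma \ref{etale}, at the image of an arithmetic point of $A$. Its image in $A$ is nonzero. Put $\rho_\alpha=\cR^{n_\alpha}(r_\alpha)$. For a level-raising prime $\fl$, let $\phi$ be a Frobenius of $F_\fl$ and put $x_\fl=\det(1-\phi\mid\rho_0)$.

\begin{proposition}\label{reciprocity}
For every open ideal $\fa\subset A$ there is an open ideal $\fa'\subseteq\fa$ with the following property. Let $Q$ be a tame datum, and let $\fl$ be a level-raising prime with $x_\fl\in\fa'$ whose residue characteristic is prime to $S\cup Q$. Then there is a class
\[
\kappa_\fl\in\rH^1\big(G_{S\cup Q\cup\{\fl\}},(\cR_A/\fa)[\Delta](\chi)\big)
\]
whose localization at each $w\in S$ lies in the image of $L_w[\Delta]$. Its singular part at $\fl$ is $\eta\,\varphi(\lambda_Q)$ times a generator of $\rH^1_{\mathrm{sing}}$, which is free of rank one over $(A/\fa)[\Delta]$.
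\end{proposition}

We first recall the geometric input. Let $\bV'$ be the indefinite datum obtained by changing $\bV$ at $\fl$. Fix a product level at $\PP^+$. Let $H_\alpha$ be the middle cohomology of the Shimura variety of rank $n_\alpha$ for $\bV'$, and let $\Gamma_\alpha$ be the space of forms of rank $n_\alpha$ for $\bV$. All groups have coefficients dual to $\xi$, carry their natural Tate twists, and are localized as in \cite[\S9]{Liu}.

Over $\Z_\ell^{\mathrm{ur}}$, these Shimura varieties and that of $\sfH$ have strictly semistable models $\bM_\alpha$ and $\bM_\sfH$ \cite[\S\S5.2, 5.3, 5.10]{LTXZZ}. Each special fiber is a union $\rM^\circ\cup\rM^\bullet$ of two smooth divisors. Their intersection $\rM_\alpha^\dagger$ is a disjoint union of Fermat hypersurfaces of dimension $n_\alpha-2$. The maps $\pi_\alpha\colon\bM_\sfH\to\bM_\alpha$ are finite and pull the two divisors back to the two divisors. Integration over explicit proper cycles defines Hecke equivariant, Frobenius invariant maps
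\[
\nabla^\alpha\colon\rH^{2r_\alpha}(\rM_\alpha^\circ)\oplus\rH^{2r_\alpha}(\rM_\alpha^\bullet)\to\Gamma_\alpha
\]
with the following properties.
\begin{itemize}
\item[(R1)] The module $H_1$ is unramified, and is the middle cohomology of
\[
\rH^{2r_1-2}(\rM_1^\dagger)\to\rH^{2r_1}(\rM_1^\circ)\oplus\rH^{2r_1}(\rM_1^\bullet)\to\rH^{2r_1}(\rM_1^\dagger).
\]
The map $\nabla^1$ kills the image of the first arrow \cite[Lemma 9.2]{Liu}.
\item[(R2)] The composite of the signed restriction and Gysin maps
\[
\rH^{2r_0-2}(\rM_0^\circ)\oplus\rH^{2r_0-2}(\rM_0^\bullet)\to\rH^{2r_0-2}(\rM_0^\dagger)\to\rH^{2r_0}(\rM_0^\circ)\oplus\rH^{2r_0}(\rM_0^\bullet)
\]
with $\nabla^0$ lands in $x_\fl\Gamma_0$ \cite[Lemma 9.3(3)]{Liu}. The operator $\mathtt C_\fl$ used there is a unit times $x_\fl$, by \cite[Appendix B]{LTXZZ}.
\item[(R3)] Modulo $x_\fl$, the map $\nabla^0\otimes\nabla^1$ sends the class of $\rM_\sfH^\circ\sqcup\rM_\sfH^\bullet$ to the definite period multiplied by an invertible Hecke operator at $\fl$. This is the intersection computation in \cite[Theorem 5.11.5 and the proof of Theorem 7.2.8(3)]{LTXZZ}.
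\end{itemize}
Properties (R1) and (R2) require only (G1) and (G2). The computation in (R3) takes place on the special fiber and does not involve Galois representations. It is compatible with pullback to smaller level and with the decomposition into connected components. Hence it holds with coefficients, for Hecke translates, and for cycles weighted by $\chi_\sfH$, up to one common factor in $\Delta$.

For $n=1$, the models $\bM_1$ and $\bM_\sfH$ are \'etale, $\nabla^1$ is the identity, and (R2) and (R3) are read off from the dual graph of the curve $\bM_0$. For $F^+=\Q$ the models need not be proper. We then use, as in \cite[Lemma 5.2.7 and \S6.1]{LTXZZ}, that nearby cycles still compute the cohomology of the generic fiber, and that compact supports make no difference after localization.

\begin{proof}[Proof of Proposition \ref{reciprocity}]
\emph{Step 1: the restriction to inertia.} Let $I$ be inertia at $\fl$. By (G2) we have $\rH^{2r_0}(\bM_0[1/\ell])=\rH^1(I,H_0)$. Let $\cF$ be the image of $\rH^{2r_0}(\bM_0)$ in this group.

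Suppose that a class on $\bM_0$ dies in $\cF$. It is then supported on the special fiber. Since $\rM_0^\dagger$ has no odd cohomology, Mayer--Vietoris and purity write it as a sum of Gysin images from $\rM_0^\circ$ and $\rM_0^\bullet$. The divisor $\rM_0^\circ+\rM_0^\bullet$ is principal, so the restriction of the class to the two components lies in the image of the composite in (R2). Thus $\nabla^0$ induces a map $\cF\to\Gamma_0/x_\fl$.

Let $f$ be a linear form on $\Gamma_1$. The form $f\circ\nabla^1$ is given by a pair of classes on $\rM_1^\circ$ and $\rM_1^\bullet$. By (R1) they agree on $\rM_1^\dagger$, so they come from a class $b\in\rH^{2r_1}(\bM_1)$. Push forward $\chi_\sfH\cdot\pi_1^*b$ along $\pi_0$, and sum over the translates that define the twisted period. This gives a class $z\in\rH^{2r_0}(\bM_0)[\Delta]$.

On the generic fiber, $z$ is the contraction of $\kappa_Q(\bV')|_I$ with $f\circ\nabla^1$. On the special fiber, transversal base change and the projection formula identify $\nabla^0(z)$ with the contraction of the element in (R3) with $f$. Therefore
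\begin{equation}\label{eq:geom}
(1\otimes\nabla^1)(\kappa_Q(\bV')|_I)\in\cF\otimes\Gamma_1[\Delta],\quad\text{and $\nabla^0\otimes1$ sends it to a unit times $\lambda_Q$.}
\end{equation}

\emph{Step 2: changing coefficients.} Let $\fa'$ be any open ideal containing $x_\fl$. Choose an open product subgroup $\rI\subseteq\rI^0$ such that $\cD\to A/\fa'$ factors through $\cD_\rI$. Everything in Step 1 commutes with Hecke correspondences at $p$. We may therefore pass to ordinary parts, so that $\Gamma_0\otimes\Gamma_1=\cD_\rI$ and $H_0\otimes H_1=\cD_\rI(\bV')$.

By (E1) we can write $H_\alpha=D_\alpha\otimes\rho'_\alpha$, where $\rho'_\alpha$ is the universal conjugate self-dual deformation allowed to ramify at $\fl$. Its ring of coefficients is topologically generated by traces of Frobenius. So the Hecke equivariant maps above are linear over that ring. Fix generators of the lines in $\rho'_\alpha$ on which $\phi$ is residually $1$, and of the line in $\rho_0'$ on which it is residually $\ell^2$.

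Restricting $\nabla^1$ to the first line gives a map $D_1\to\Gamma_1$. Hence we obtain a Galois equivariant map $H_1\to\Gamma_1\otimes\rho_1$.

At $\fl$, each representation occurring in $H_0[1/p]$ is the sum of an unramified representation and a Steinberg block with eigenvalues $1$ and $\ell^2$ \cite[\S6.4 and Appendix C]{LTXZZ}. The Hecke algebra of $H_0$ is reduced. So $x_\fl$ is zero in it, and the monodromy has a single nonzero entry $\nu$, which maps the line for $1$ to the line for $\ell^2$. The part of $\rH^1(I,H_0)$ on which $\phi$ is residually $1$ is therefore $D_0/\nu D_0$. Modulo $\nu$ the representation is unramified at $\fl$. Thus $D_0/\nu D_0$ is an $R^{n_0}$-module killed by $x_\fl$, once we discard the summands whose residual character of $\mathsf T^{n_0}$ does not occur in $\cE^{n_0}$.

By purity $x_\fl$ is injective on $\Gamma_0$. Hence $\Gamma_0/x_\fl$ is isomorphic to the $x_\fl$-torsion of $\Gamma_0\otimes\Q_p/\Z_p$. By (E1), the latter module is injective over the group ring through which $\Lambda^{n_0}$ acts. Apply Lemma \ref{etale}(2) to $\nabla^0$, on the part of $\cF$ contained in $D_0/\nu D_0$. It gives an $R^{n_0}$-linear extension
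\[
D_0/\nu D_0\to\Gamma_0\otimes\Q_p/\Z_p
\]
of $\eta\nabla^0$, which automatically lands in the $x_\fl$-torsion. We obtain a Galois equivariant map $H_0\to(\Gamma_0/x_\fl)\otimes\rho_0$.

Tensor the two maps and compose with $\varphi$. This gives a $\Lambda[\Gamma_F]$-linear map
\begin{equation}\label{eq:pi}
\cD_\rI(\bV')\to\cR_A/\fa'.
\end{equation}
Let $\kappa_\fl$ be the image of $\kappa_Q(\bV')$. The eigenvalue $\ell^2$ of $\phi$ is residually simple on $\cR_A$. So the singular part of $\kappa_\fl$ lies on the product of the line for $\ell^2$ in $\rho_0$ and the line for $1$ in $\rho_1$. By \eqref{eq:geom} it has the required value.

\emph{Step 3: the conditions at $S$.} Only places $w\mid p$ need attention. For an open ideal $\mathfrak b$, let $\mathcal L(\mathfrak b)\subseteq\rH^1(F_w,\cR_A/\mathfrak b)$ be the union of the images of $\rH^1_f(F_w,\cD_\rI(\bV'))$. Here the union runs over all $\fl$, all $\rI$, and all $\Lambda[\Gamma_F]$-linear maps $\cD_\rI(\bV')\to\cR_A/\mathfrak b$. These finite sets form an inverse system.

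Let $c$ lie in the limit. Let $y$ be an arithmetic point, with prime ideal $\fp_y$, and take $\mathfrak b=(\fp_y,p^j)$. By (E1), each of the maps factors through a level that is bounded in terms of $y$. By (E2), the representations of that level become semistable over one finite extension of $F_w$, independent of $\fl$, and have bounded weights. The same holds for their extensions given by classes in $\rH^1_f$. T.~Liu's theorem now shows that $c_y\in\rH^1_g=\rH^1_f$. Hence $c\in L_w$.

By finiteness there is $\fa'\subseteq\fa$ such that, for all $w\mid p$, the set $\mathcal L(\fa')$ maps into the image of $L_w$ modulo $\fa$. Use this $\fa'$ in \eqref{eq:pi} and reduce modulo $\fa$.
\end{proof}

\section{Patching and proof of Theorem \ref{integral}}

In this section we let the exponent of the tame datum tend to infinity. Fix $A$, $\varphi$ and $\zeta$ as in Theorem \ref{integral}, and a nonprincipal ultrafilter on the positive integers.

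A \emph{tame family} $Q=(Q_m)$ is a sequence of tame data of exponent $m$ and of fixed length $r$. Put $\bA=A[[T_1,\dots,T_r]]$, where $1+T_i$ corresponds to the $i$-th generator of $\Delta$. Let $\GG$ be the ultraproduct of the groups $G_{S\cup Q_m}$. The characters $\chi$ have a limit $\GG\to\bA^\times$, and $\GG$ acts on $\bR=\cR_A\otimes\bA(\chi)$.

We use only those cochains of $\GG$, and of its decomposition groups, whose images in finite modules are ultralimits of continuous cochains. With finite coefficients the cohomology is then the ultraproduct of the usual groups. These have bounded order because $r$ is fixed. The cochain complex of $\bR$ has flat complete terms and commutes with tensoring by finitely generated modules. Hence it is perfect.

Cup products and their commutativity homotopies are given by universal formulas, so they are defined on these cochains. Local and global duality hold with finite coefficients because they hold for each $m$. By Nakayama's lemma they hold for the perfect complexes.

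At $w\in S$ the local complex is $\mathrm R\Gamma(F_w,\cR_A)\otimes\bA$. At $w_i$ it is the Koszul complex of $(\phi_i-1,T_i)$ on $\bR$, and at $\overline w_i$ it is the dual one. Define $C_Q$ as in \eqref{eq:SC}, with the conditions $L_w\otimes\bA$ at $S$ and no condition at $Q$. The argument of \S\ref{s:selmer} shows that $C_Q$ is alternating at a prime $\fP$ if $\fP\cap A$ has height at most one and the local complexes at $Q$ are acyclic at $\fP$. We call such primes \emph{clean}.

The ultralimit of the $\varphi(\lambda_{Q_m})$ or of the $\varphi(\kappa_{Q_m})$ is an element $\zeta_Q$ of $\bA$, respectively of $\rH^1(C_Q)$. In the limit, (N) is an equality.

\begin{lemma}\label{annihilate}
Let $\bV$ be definite and let $W$ be a finitely generated $\bA$-module. Suppose that $s\in\rH^1(\GG,\bR\otimes W)$ lies in the image of $L_w\otimes W$ at each $w\in S$ and is trivial at $Q$. Then $T_i^2\eta\zeta_Qs=0$ for every $i$.
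\end{lemma}

\begin{proof}
We may assume that $W$ is finite and work at one index $m$. Let $\fa\subset A$ be an open ideal killing $W$, and take $\fa'$ from Proposition \ref{reciprocity}. Put $s'=\eta\zeta_Qs$. For $\fl$ as in that proposition, pair $s$ with the conjugate of $\kappa_\fl$. All local terms away from $\fl$ vanish, and the pairing of unramified with singular classes at $\fl$ is perfect. So global reciprocity gives $\mathrm{loc}_\fl\,s'=0$.

Let $\sigma\in\Gamma_{F^+}$ be the prime-to-$p$ part of a Frobenius at a prime given by (LR). Then $\sigma^2$ has the exact eigenvalue $1$ on $\rho_0$ and on $\rho_1$. Choose a finite Galois extension $F_*/F^+$ that is the compositum of the field cut out by $\chi$ and a field unramified outside $S$. Take it so large that $\Gamma_{F_*}$ acts trivially on $\bR\otimes W$, and that almost all primes of degree one with Frobenius $\sigma$ in $F_*$ are level-raising with $x_\fl\in\fa'$.

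Let $\mathrm{pr}\colon\bR\otimes W\to W$ be the quotient by $\sigma^2-1$. Apply the Chebotarev theorem to $\sigma$ and to $a\sigma$, for $a\in\Gamma_{F_*}$. We obtain
\[
\mathrm{pr}\,s'(a)+\mathrm{pr}\,s'(\sigma a\sigma^{-1})=0.
\]
Let $\tau$ be an element of inertia at $w_i$ that acts by $u=1+T_i$. Replacing $a$ by $\tau a\tau^{-1}$ multiplies the two terms by $u$ and $u^{-1}$. Hence $\mathrm{pr}(T_is'(a))=0$.

The elements $T_is'(a)$ span a Galois submodule, which by (G1) has the form $\bR\otimes W'$. So $W'=0$, and $T_is'$ is inflated from $\Gal(F_*/F)$. The element $\tau$ is central in that group, so $u-1=T_i$ kills its cohomology.
\end{proof}

\begin{lemma}\label{generic}
Let $\fP$ be a clean prime not containing $T_1$, with residue field $k$, and put $\cS=\rH^1(C_Q\otimes k)$. One can enlarge $Q$ by finitely many primes $w'$ such that:
\begin{enumerate}
\item the Frobenius at each $w'$ acts trivially on $\cR_A$, and $\chi$ sends it to $(1+T_1)^2$ in $k$;
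\item the Bockstein maps $\beta_{w'}\colon\cS\to\rH^2(C_Q\otimes k)=\cS^\vee$ in the new variables span the space of alternating forms on $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=\bR\otimes k$, and let $\overline V$ be its conjugate. Let $\NN\subseteq\GG$ be the subgroup that is trivial on $\cR_A$, on $V$, and on the fields $K_m(S\cup Q_m)$. It is normal and stable under conjugation.

Let $\tau$ be an element of inertia at $w_1$ with $\chi(\tau)=1+T_1$. Since $p$ is unramified in $F$, there is $\sigma_0\in\Gamma_F$ with $\epsilon(\sigma_0)=-1$. Put $\tau'=\tau\sigma_0\tau\sigma_0^{-1}$. It is trivial on $\cR_A$ and on the Kummer fields. It acts on $V$ by $u=(1+T_1)^2$ and on $\overline V$ by $u^{-1}$, and $u^2\neq1$ in $k$. In particular $V$ and $\overline V$ are nonisomorphic. They are absolutely irreducible by (G1).

For $c,d\in\cS$, put $\overline d(g)=d(\overline g)$. The class $c\cup\overline d\in\rH^2(\GG,k(1))$ is trivial at $S$ by orthogonality, and at $Q$ by acyclicity. As $O_{F,S}$ is principal, it is the coboundary of a cochain $e$. When $g-1$ is invertible on $V$, put
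\[
h(g)=e(g)-\langle(g-1)^{-1}c(g),d(\overline g)\rangle.
\]

Let $g\in\tau'\NN$. By the Chebotarev theorem, choose primes $w'_m$ whose Frobenius agrees with $g$ on $K_m(S\cup Q_m)$. We also make it agree with $g$, to a precision tending to infinity, for $\cR_A$, for $\chi$, and for the cochains $c,d,e$ and their conjugates, with $c,d$ in a basis of $\cS$. Let $\chi'$ be the limit of the characters $\chi_{w'_m}$, formed with $S'=S\cup Q_m$. Then (1) holds, so the local complexes of $V$ at $w'$ and $\overline w'$ are acyclic. We claim that, with a universal sign,
\begin{equation}\label{eq:bock}
\beta_{w'}(c,d)=\pm\big(h(g)+h(\overline g)\big).
\end{equation}

Indeed, the Bockstein of $c$ is represented by $\chi'\cup c$. This cocycle vanishes on the decomposition groups at $S\cup Q$. At a new place, $c$ is the coboundary of a unique vector $v$, and $-\chi'\cup v$ trivializes $\chi'\cup c$. Globally, $-\chi'\cup e$ trivializes $\chi'\cup c\cup\overline d$. So the Poitou--Tate pairing is, up to sign, the sum over the new places of the invariants of $\chi'\cup(e-v\cup\overline d)$. The second factor is an unramified cocycle. Hence only $w'$ and $\overline w'$ contribute, and there $\chi'$ is the tame character on inertia. This gives \eqref{eq:bock}.

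Now compare $g=\tau'[a,b]$ with $g=\tau'$, for $a,b\in\NN$. The cocycles $c$ and $\overline d$ vanish on $[a,b]$, and the equation for $e$ gives
\[
h(\tau'[a,b])-h(\tau')=e([a,b])=\langle c(b),d(\overline a)\rangle-\langle c(a),d(\overline b)\rangle.
\]
So the span of the available Bockstein forms contains
\begin{equation}\label{eq:form}
(c,d)\mapsto\langle c(b),d(\overline a)\rangle-\langle c(a),d(\overline b)\rangle+\langle c(\overline b),d(a)\rangle-\langle c(\overline a),d(b)\rangle.
\end{equation}

Evaluation at $a$ and at $\overline a$ defines an equivariant map $\NN\to\Hom(\cS,V)\oplus\Hom(\cS,\overline V)$. Its image spans the target. Otherwise, as $V\not\simeq\overline V$, some nonzero $c\in\cS$ would vanish on $\NN$. This is impossible, because $\tau'$ is central in $\GG/\NN$ and acts on $V$ by $u\neq1$.

The form \eqref{eq:form} is bilinear in the images of $a$ and $b$. We may therefore replace these images by $(f\otimes v,0)$ and $(0,f'\otimes v')$, with $f,f'\in\cS^\vee$ and $\langle v,v'\rangle=1$. The result is $f'\otimes f-f\otimes f'$. Such forms span all alternating forms, and finitely many $w'$ suffice.
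\end{proof}

\begin{proposition}\label{heightone}
Let $\fP$ be a clean prime of height one that does not contain every $T_i$. If $\zeta_Q\neq0$, then $\zeta_Q$ bounds $C_{Q,\fP}$.
\end{proposition}

\begin{proof}
We may assume that $T_1\notin\fP$. Let $\varpi$ be a uniformizer of $\bA_\fP$. Let $Q'$ be the family given by Lemma \ref{generic}, with new variables $T'$. The localization $B'$ of $\bA[[T']]$ at $(\fP,T')$ is regular, and this prime is clean. Let $\Phi$ be a minimal alternating matrix for $C_{Q'}$ over $B'$, of size $s=\dim\cS$.

Modulo $\varpi$, the linear part of $\Phi$ is $\sum T'_{w'}\beta_{w'}$. So $\varpi$ and the entries of $\Phi$ above the diagonal are part of a regular system of parameters. Passing to initial forms, we obtain the following from the case of the generic alternating matrix.
\begin{itemize}
\item If $s>0$ is even, then $\Pf\Phi$ is a prime element that does not divide $\varpi$.
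\item If $s$ is odd, then the entries of $\pfv\Phi$ are coprime. Hence $\ker\Phi=B'\pfv\Phi\neq0$.
\end{itemize}
Setting $T'=0$ turns $C_{Q'}$ into $C_{Q,\fP}$. By (N) and Lemma \ref{generic}(1), it turns $\zeta_{Q'}$ into a unit times $\zeta_Q$. In particular $\zeta_{Q'}\neq0$.

In the indefinite case $\zeta_{Q'}\in\ker\Phi$. So $s$ is odd and $\zeta_{Q'}\in B'\pfv\Phi$.

In the definite case, Lemma \ref{annihilate} shows after localization that $\eta\zeta_{Q'}$ kills the kernel of $\Phi$ modulo any ideal of $B'$. The zero ideal shows that $s$ is even. If $s>0$, the kernel modulo $\Pf\Phi$ is a nonzero torsion free module over a domain, so $\Pf\Phi$ divides $\eta\zeta_{Q'}$. Now $\eta$ is a unit times a power of $\varpi$. Hence $\Pf\Phi$ divides $\zeta_{Q'}$, which is also true for $s=0$.

In both cases set $T'=0$ and apply Lemma \ref{bound}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
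Take $g$ from Lemma \ref{element}, and put $P=\det(1-g\mid\cR_A)\neq0$. Choose a tame family $Q$ of length two whose two Frobenius elements act on $\cR_A$ as $g$ in the limit. Let $z$ be a prime of height one in $A$. Let $B$ be the localization of $\bA$ at $(z,T_1,T_2)$, and put $\fp=(T_1,T_2)$. Then $B$ is regular, and $\fp$ is clean because $P\neq0$.

A prime of height one in $B$ that contains $T_i$ equals $(T_i)$, so it is contained in $\fp$. Hence every prime of height one in $B$ is clean and misses $T_1$ or $T_2$. By (N), the reduction of $\zeta_Q$ modulo $\fp$ is a unit times $P^2\zeta\neq0$. Proposition \ref{heightone} and Lemma \ref{bound}(2) show that $P^2\zeta$ bounds $C_Q\otimes A_z$.

The cone of $C_z\to C_Q\otimes A_z$ is the sum of the singular local complexes at the four places of $Q$. Each has the form $[\cR_z\to\cR_z]$, in degrees $1$ and $2$, with determinant a unit times $P$. Thus $\Det(C_Q\otimes A_z)=P^4\Det C_z$, and $\zeta$ bounds $C_z$. Lemma \ref{bound}(1) gives the ranks and the inequality at $z$. Finally, $\cS_A$ is torsion free by (G1).
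\end{proof}

\section{Specialization and proof of Theorem \ref{main}}

In this section we apply Theorem \ref{integral} to the full eigenvariety, where no divisor consists of trivial zeros, and then specialize to $\sE'$.

By Lemma \ref{etale}(1), the ring $\cE_\rJ\otimes_{\Lambda_\rJ}\Q_q[\rI^0/\rI]$ is a product of fields for every open $\rI\supseteq\rJ$. So on the normal locus the local conditions of \cite[Definition 5.1]{Liu} are the $L_w^\BK$. At points of codimension at most one, (E1) also gives
\[
\rH^1_f(F,\sD_\rJ)^\sfH=(\sD_\rJ^\flat)^\sfH\otimes\rH^1_f(F,\sR_\rJ).
\]
The modules $L_w^\BK$ and $L_w$ agree generically. Hence part (1) of Conjecture \ref{conj} follows from Theorem \ref{integral}.

Now fix a point $z\in\sE'$ of codimension one, with local ring $O$ and uniformizer $\varpi$. Let $B$ be the local ring of the full eigenvariety $\Spec\sE$ at $z$, and let $\fp$ be the kernel of $B\to O$.

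\begin{lemma}\label{regular}
\begin{enumerate}
\item The ring $B$ is regular, and $\sD^\flat_z$ is free over $B$.
\item For $w\in\PP$, no diagonal character of $\cR|_{\Gamma_{F_w}}$ is trivial at a prime $\fq$ of height one in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The kernel of $\Lambda\to\Lambda_\rJ$ generates an ideal $\mathfrak b\subset B$ with $\dim B-1$ generators. By (E1) its radical is $\fp$. Lemma \ref{etale}(1), applied at an arithmetic point of $\sE'$, shows that $\mathfrak bB_\fp=\fp B_\fp$. By the associativity formula, the parameter ideal $(\mathfrak b,\varpi)$ has multiplicity one. The ring $B$ is unmixed, since $\cE$ is finite and torsion free over $\Lambda$. So $B$ is regular by \cite[Theorem 40.6]{Nag}. The module $\sD^\flat_z$ is maximal Cohen--Macaulay by (E1), hence free.

(2) The character has the form $\psi^n_{w,i}\psi^{n+1}_{w,j}\epsilon^n$. Its triviality on inertia defines a subset of weight space of codimension $[F_w:\Q_p]$. If it is trivial at $\fq$, then $F_w=\Q_p$ and the closure of $\fq$ maps onto a component of this subset.

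That component contains a classical weight whose algebraic part is a power of the determinant on $\mathrm U(\mathrm V_n)$, and whose smooth characters at $w$ are pairwise distinct within each factor. At a point above this weight there is no monodromy at $w$. So all Frobenius eigenvalues have weight $-1$ by (E2), and the trivial character cannot occur.
\end{proof}

Choose a coordinate on $\sD^\flat_z$ that attains the order of vanishing of the period over $O$. After scaling by a unit of $B$, it gives a map $\varphi$ as in Theorem \ref{integral}, for the branch of the full eigenvariety through $z$. Let $\zeta$ be the resulting element, and let $\zeta_O\neq0$ be its specialization. The multiplicity of $z$ in $\per_{\sE'}$ is the length of $O/\zeta_O$, respectively of $\rH^1_f(F,\sR_\rJ)_z/\zeta_O$.

Let $C_B^+$ and $C_O^+$ be the Selmer complexes over $B$ and $O$ with local conditions $\mathrm R\Gamma(F_w,\cR_w^+)$ at $\PP$ and $L_w[-1]$ at $S\setminus\PP$. By \S\ref{s:selmer}, both $C^+_{B,\fp}$ and $C_O^+$ are alternating.

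\begin{proposition}\label{nekovar}
The element $\zeta$ specializes to an element that bounds $C_O^+$. In the definite case this element is $\zeta_O$. In the indefinite case it is a lift of $\zeta_O$ to $\rH^1(C_O^+)$.
\end{proposition}

\begin{proof}
Let $\fq\subset B$ have height one. By Lemma \ref{regular}(2), the fiber of $\cR/\cR_w^+$ at $\fq$ has no invariants. Hence, at $\fq$, the module $\rH^1(F_w,\cR/\cR_w^+)$ is torsion free, and $\rH^2(F_w,\cR_w^+)$ vanishes by duality. With Lemma \ref{local}(3) this gives $\mathrm R\Gamma(F_w,\cR_w^+)_\fq=L_{w,\fq}[-1]$.

The proof of Theorem \ref{integral} now shows that $\zeta$ bounds $C^+_{B,\fq}$. By Lemma \ref{bound}(2), its reduction bounds $C_B^+\otimes^{\mathrm L}O$. This complex agrees with $C_O^+$ over the fraction field of $O$. It remains to prove that $\Det C_B^+\otimes O\subseteq\Det C_O^+$, and we do so for each local condition.

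Let $W$ be a saturated submodule of a finite free $B$-module $E$, and suppose that it is a direct summand at $\fp$. Let $W_O\subseteq E\otimes O$ be the saturated submodule with the same generic fiber. The map $\det W\to\bigwedge^{\operatorname{rank}W}E$ is defined outside codimension two, so it extends over $B$. Its reduction lands in the saturated line $\det W_O$. Thus
\begin{equation}\label{eq:det}
\det W\otimes O=\varpi^j\det W_O\quad\text{with }j\geq0.
\end{equation}

For $w\notin\PP$, represent $\mathrm R\Gamma(F_w,\cR_B)$ by a complex $E^0\to E^1\to E^2$ of finite free modules. Apply \eqref{eq:det} to the module $W\subseteq E^1$ of cocycles with class in $L_w$. This is allowed by Lemma \ref{local}, and it gives the required inclusion.

For $w\in\PP$, apply \eqref{eq:det} to $W=\cR_w^+$. The cone of $W\otimes^{\mathrm L}O\to W_O$ has cohomology of finite length, with Euler characteristic $j$. By the local Euler characteristic formula, the determinant of $\mathrm R\Gamma(F_w,W)\otimes^{\mathrm L}O$ is $\varpi^{j[F_w:\Q_p]}$ times that of $\mathrm R\Gamma(F_w,W_O)$.
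\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
We work over $O$. The kernel of $\rH^1(C_O^+)\to\rH^1(G_S,\cR)$ is $\bigoplus_{w\in\PP}\rH^0(F_w,\cR/\cR_w^+)$. By Proposition \ref{nekovar}, the module $\rH^1(C_O^+)$ is either zero, or free of rank one with nonzero image. So this kernel vanishes. It follows that $\rH^1(F_w,\cR_w^+)$ has finite colength in $L_w^\BK$, and that $\rH^2(F_w,\cR_w^+)$ has finite length.

Let $Y$ be the quotient of $\rH^2_c(G_S,\cR)$ by the first cohomology of the local conditions of $C_O^+$. Then $Y$ surjects onto $\sX_{\rJ,z}$ with kernel of finite length. There is also an exact sequence
\[
0\to Y\to\rH^2(C_O^+)\to\bigoplus_{w\in\PP}\rH^2(F_w,\cR_w^+)\to0.
\]
In the definite case, Lemma \ref{bound}(1) now gives \eqref{eq:main} at $z$. In the indefinite case it gives
\[
\length\sX_{\rJ,z}^\tor\leq\length\rH^2(C_O^+)^\tor\leq2\length\big(\rH^1(C_O^+)/\zeta_O\big).
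\]
This suffices, because $\rH^1(C_O^+)\subseteq\rH^1_f(F,\sR_\rJ)_z$.

Finally let $z$ lie outside the tempered locus. Generically, $\mathrm{Gr}^0_w$ is a direct sum of characters contained in $\cR/\cR_w^+$, and for some $w$ one of these characters is trivial at $z$. The corresponding saturated line gives an invariant vector in $(\cR/\cR_w^+)/\varpi$. By local duality, $\rH^2(F_{\overline w},\cR^+_{\overline w})\neq0$.
\end{proof}

\section{A counterexample}

In this section we prove Theorem \ref{counter}. Let $E_0/\Q$ be an elliptic curve of conductor $11$. It has $a_{23}=-1$, and its representation modulo $23$ is surjective \cite[\S5.5]{Ser}. The prime $p=23$ splits in $F^+=\Q(\sqrt2)$ as $v_1v_2$.

We apply \cite[Theorem B]{FH} twice. It provides a quadratic twist with nonzero central value and finitely many prescribed local components, as soon as these allow the root number $+1$.

First choose a quadratic twist $E$ of $E_0/F^+$ with $L(E/F^+,1)\neq0$, by a character that is unramified at $v_1$ and $v_2$ and nontrivial at $v_1$. The sign can be adjusted at the multiplicative prime above $11$. Then $a_{v_1}(E)=1$, so the unit root $\alpha$ at $v_1$ satisfies $\alpha\equiv1\bmod p$.

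Next choose a CM extension $F/F^+$, split at $v_1$, at $v_2$ and at the bad primes of $E$, with $L(E/F,1)\neq0$. The root number is $+1$ because $F^+$ has two real places.

The Galois closure $\widetilde F$ of $F/\Q$ is solvable and unramified at $p$. So $\Gamma_{\widetilde F}$ surjects onto $\GL(E[p])$. This gives (G1). It also gives (G2), since $\rH^0$ and $\rH^2$ of a Shimura curve are Eisenstein. There is an element of $\Gamma_{F^+}$ that is complex conjugation on $\widetilde F$ and has eigenvalues $1$ and $2$ on $E[p]$. Almost all primes of degree one with this Frobenius are level-raising, which gives (LR).

Let $D$ be the quaternion algebra over $F^+$ that is ramified exactly at the real places. Write $D=F\oplus Fj$, and take $\mathrm V_1=Fj$ and $\mathrm V_2=D$ with the reduced norm. The adjoint group of $\mathrm U(\mathrm V_2)$ is $D^\times/F^{+\times}$, and $\sfH$ maps isomorphically onto the torus $F^\times/F^{+\times}$.

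Take $\xi$ trivial, $\PP^+=\{v_1,v_2\}$, the set $\spadesuit^+$ large, and the level at $\spadesuit^+$ small. Let $\rJ$ be the kernel of the projection of $\rI^0$ onto the units of $\mathrm U(\mathrm V_1)(F^+_{v_2})$. The trivial character of $\mathrm U(\mathrm V_1)$ and the transfer of $E$ to $D$ define an arithmetic point $y$ with $V_y=V_pE$. The toric period is nonzero by Waldspurger's theorem \cite{Wal}. The places $v_1$ and $v_2$ split in $F$ and $E$ has good reduction there, so $\lambda_\rJ(y)\neq0$ by \cite[Remark 6.4]{Liu}.

For this $\rJ$ only the character of $\mathrm U(\mathrm V_1)$ varies, so $\Spec\sE_\rJ$ is regular. Its component $\sE'$ through $y$ parametrizes the twists $V_pE\otimes\chi$. Here $\chi$ runs over the characters of the anticyclotomic $\Z_p$-extension of $F$ unramified outside $v_2$.

Let $w\mid v_1$, and let $\pi$ generate a power of $w$. Since $\pi/\overline\pi$ is not a root of unity, the Frobenius $\phi_w$ is nontrivial in this $\Z_p$-extension. The character $\mathrm{Gr}^0_w$ is unramified and sends $\phi_w$ to $\alpha\chi(\phi_w)$. As $\alpha$ is a principal unit, some $\chi$ satisfies $\alpha\chi(\phi_w)=1$. This point is a prime divisor of $\sE'$ outside the tempered locus. By \eqref{eq:main}, the equality in Conjecture \ref{conj}(2) fails there. \qed

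\end{document}
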